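\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Negatively curved $3$-manifolds without stable minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lima asked whether every Riemannian metric on a closed non-Haken hyperbolic $3$-manifold admits a closed embedded minimal surface with stable two-sided cover. We show that the answer is no, even for metrics of negative sectional curvature. Our examples are all but finitely many Dehn fillings of any hyperbolic once-punctured torus bundle.
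\end{abstract}
\maketitle

\section{Introduction}

Stable minimal surfaces in a closed $3$-manifold usually come from its topology. If the manifold is Haken, then minimizing area produces, in every metric, an embedded minimal surface whose two-sided cover is stable \cite{FHS}. Positive Ricci curvature rules such surfaces out. This paper concerns the non-Haken hyperbolic manifolds, to which neither statement applies.

Meeks, P\'erez and Ros \cite{MPR} conjectured that a closed Riemannian $3$-manifold containing no closed embedded minimal surface with stable two-sided cover is finitely covered by the $3$-sphere. Lima \cite{Lima} found Seifert fibered counterexamples, using an argument of Pitts and Rubinstein that relies on the Killing field tangent to the fibers. He observed that the non-Haken hyperbolic manifolds are the only remaining case, and asked whether every Riemannian metric on such a manifold admits a surface of this kind.

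We answer this question in the negative, and our metrics have negative curvature.

\begin{theorem}\label{thm:closed}
Let $X$ be an orientable once-punctured torus bundle with pseudo-Anosov monodromy. All but finitely many Dehn fillings of $X$ carry a metric of negative sectional curvature in which no closed embedded minimal surface has a stable two-sided cover.
\end{theorem}

For example, this applies to all but finitely many surgeries on the figure-eight knot. With finitely many exceptions, the fillings of $X$ are hyperbolic by work of Thurston and non-Haken by \cite{FH}. Meeks, P\'erez and Ros \cite{MPR} proved that the theorems of Frankel and Lawson, familiar from positive Ricci curvature, hold in any closed $3$-manifold without such surfaces. So they can also hold in negative curvature.

\begin{cor}
In the metrics of Theorem \ref{thm:closed}, any two closed immersed minimal surfaces intersect, and every closed embedded two-sided minimal surface is a Heegaard surface.
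\end{cor}

We deduce Theorem \ref{thm:closed} from its analogue for the bundle itself.

\begin{theorem}\label{thm:cusped}
The manifold $X$ carries a complete finite volume metric of negative sectional curvature, constant outside a compact set, in which no closed embedded minimal surface has a stable two-sided cover.
\end{theorem}

Lima also singles out the special case of his question in which the metric is the hyperbolic one. Our metrics have variable curvature, and we do not settle that case.

The metric of Theorem \ref{thm:cusped} is very long in the circle direction, so it is locally close to a product $F\times\RR$, where vertical translation is a Killing field. Meeks and Rosenberg \cite{MR} used this field to classify the properly embedded stable minimal surfaces in such products, for $F$ closed. We have no bound on genus or area, so our limits need not be proper. We show instead that the limit seen from a \emph{typical} point of tangency with a fiber is a graph of Jenkins--Serrin type \cite{JS}. A flux computation shows that, over a one-holed torus, such a graph must cross one of its translates.

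Section \ref{sec:thin} reduces Theorem \ref{thm:closed} to Theorem \ref{thm:cusped}. We construct the metric in Section \ref{sec:metric} and study limits of stable surfaces in Section \ref{sec:leaves}. Section \ref{sec:curves} contains two lemmas about simple curves, which we use in Section \ref{sec:main} to finish the proof. Some remaining questions appear in Section \ref{sec:further}.

\section{Stable surfaces and Dehn filling}\label{sec:thin}

All $3$-manifolds are orientable. By a \emph{stable surface} we mean a closed connected embedded minimal surface whose two-sided cover is stable. We write $\Sigma$ for the surface when it is two-sided, and otherwise for its immersed two-sided cover. Let $\nu$ be the unit normal, $A$ the second fundamental form, and $J=\Delta+|A|^2+\Ric(\nu,\nu)$ the Jacobi operator. Stability means that
\[
I(\phi)=\int_\Sigma |\nabla\phi|^2-\bigl(|A|^2+\Ric(\nu,\nu)\bigr)\phi^2\ge 0
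\]
for every Lipschitz function $\phi$.

We use the following standard facts throughout. By \cite{Schoen,RST}, $|A|(x)$ is bounded in terms of a bound for the ambient sectional curvature on the unit ball about $x$. Hence stable surfaces, lifted to universal covers, have smooth pointed subsequential limits whenever the ambient metrics converge smoothly. By the same bound and embeddedness, the tangent planes at two points that are close in the ambient manifold are nearly parallel. Two minimal disks that meet either agree locally or intersect transversely somewhere. So in a limit of embedded minimal surfaces, \emph{sheets that meet coincide}. Finally, if the ambient curvature is negative, then $\Sigma$ has negative Gauss curvature and $\chi(\Sigma)<0$.

Thin parts are known to repel least area surfaces; see Hass \cite{Hass} for cusps and Farre--Vargas Pallete \cite{FVP} for Margulis tubes. Transversality statements close to Lemma \ref{lem:transverse} below appear in \cite{CHMR,MaR}. We need the following version, which is independent of the genus and of the homotopy class.

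\begin{theorem}\label{thm:filling}
Let $X$ be a complete negatively curved $3$-manifold with one end, isometric to a rank-$2$ cusp of constant curvature. If $X$ contains no stable surface, then all but finitely many Dehn fillings of $X$ carry negatively curved metrics with no stable surface.
\end{theorem}

Rescale so that the cusp has curvature $-1$, and fix a horotorus $T_0$ of small diameter $\eta$. We use the filling of Gromov and Thurston \cite{BH}. For a slope $\mu$ of length $\pi e^R$ on $T_0$, replace the cusp beyond $T_0$ by a solid torus $V$ with metric
\[
d\rho^2+\tfrac14\bigl(e^\rho-\kappa(\rho-R)e^{-\rho}\bigr)^2d\vartheta^2+\tfrac14\bigl(e^\rho+\kappa(\rho-R)e^{-\rho}\bigr)^2dz^2,\qquad 0\le\rho\le R .
\]
Here $\vartheta\in\RR/2\pi\ZZ$, and $\kappa$ is a fixed cutoff equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. We divide by the screw motion that makes $\partial V$ isometric to $T_0$ with meridian $\mu$. The curvature of $V$ tends uniformly to $-1$ as $R\to\infty$, so the filled manifold $X(\mu)$ is negatively curved for all but finitely many $\mu$. The torus $T=\{\rho=R-1\}$ bounds a compact submanifold $X'\subset X$ that does not depend on $\mu$.

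\begin{lem}\label{lem:transverse}
There are universal constants $\eta_0,R_0,c>0$ with the following property. If $\eta\le\eta_0$ and $R\ge R_0$, then every stable surface in $X(\mu)$ is transverse to the core of $V$, and meets each torus $\{\rho=\mathrm{const}\}$ with $0<\rho\le R-1$ at angles at least $c$.
\end{lem}

\begin{proof}
Otherwise there are examples with $\eta_j\to0$ and $R_j\to\infty$, and points $x_j$ at which either the angle tends to zero or the surface is tangent to the core. In the universal cover of $V$, the unit balls about $x_j$ converge to a ball in $\HH^3$. The sheets through $x_j$ subconverge to a minimal disk $D$ through its center $x$. The groups of translations in $(\vartheta,z)$ subconverge to a two-dimensional group $\mathcal G$, whose orbits are horospheres or cylinders about an axis.

Each translation in $(\vartheta,z)$ differs from a deck transformation by a translation that moves points at most $\eta_j$. Hence $D$ crosses none of its $\mathcal G$-translates. It follows that, for each Killing field $Y$ of $\mathcal G$, the Jacobi field $\langle Y,\nu\rangle$ does not change sign near $x$. If it vanishes at $x$, then it vanishes identically by the maximum principle.

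If $x$ is not on an axis, then $D$ is tangent to the orbit of $x$, so $D$ lies in that orbit. But the orbit is not minimal. If $x$ is on the axis, then the rotation field vanishes at $x$, so $D$ is rotationally symmetric and perpendicular to the axis. But the choice of $x_j$ makes $D$ tangent to the axis.
\end{proof}

The rest of the argument adapts Hatcher's proof that there are only finitely many boundary slopes \cite{Hatcher}.

\begin{proof}[Proof of Theorem \ref{thm:filling}]
Suppose that $X(\mu_i)$ contains a stable surface $\Sigma_i$ for infinitely many distinct slopes $\mu_i$. By Lemma \ref{lem:transverse}, for large $i$ the set $\Sigma_i\cap\{\rho\le R-1\}$ is a union of meridian disks. It is nonempty, because $X'$ contains no stable surface. So $\Sigma_i\cap T$ is a nonempty union of curves of slope $\mu_i$.

Near $T$ the bounds for $|A|$ and for the angle with $T$ are universal. So if $\eta$ was fixed small enough, all tangent lines of $\Sigma_i\cap T$ are within $\pi/20$ of a single direction in the flat torus $T$. After passing to a subsequence, they are within $\pi/10$ of a direction that does not depend on $i$. Orient all the curves by this direction. Then $\Sigma_i\cap T$ represents a nonzero multiple of $\mu_i$.

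Pass to a further subsequence so that the sets of tangent planes of $\Sigma_i\cap X'$ converge in the Hausdorff topology. For large $i\ne j$, each tangent plane of $\Sigma_j\cap X'$ is close to one of $\Sigma_i$. Thus the two surfaces make an angle much smaller than $c$ wherever they meet in $X'$. Perturb them slightly so that they are transverse, and so are their boundary curves on $T$.

Orient their intersection by $\nu_i\times\nu_j$, where the normals are chosen locally with $\langle\nu_i,\nu_j\rangle>0$. This does not depend on the choice. At a point of $T$ we may take both normals to point to the left of the oriented curves. The sign of the intersection point on $T$ then records whether the oriented arc enters or leaves $X'$. The two ends of each arc therefore cancel, and $\mu_i\cdot\mu_j=0$. This is impossible for distinct slopes.
\end{proof}

\section{Mapping tori with slowly varying fibers}\label{sec:metric}

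From now on $X$ is as in Theorem \ref{thm:closed}, and $F$ is the once-punctured torus. We build the metric from a Weil--Petersson geodesic. Metrics with minimal fibers were obtained from such geodesics by Guo, Gupta and Huang \cite{GGH} and by Rudd \cite{Rudd}. The function $n$ below is the one that appears in Wolpert's curvature formulas \cite{Wolpert}.

\begin{prop}\label{prop:metric}
There are smooth families of complete metrics $g_s$ and positive functions $n_s$ on $F$, and a diffeomorphism $\Phi$ with mapping torus $X$, such that $g_{s+1}=\Phi^*g_s$, $n_{s+1}=n_s\circ\Phi$, and the following hold.
\begin{enumerate}
\item The area form of $g_s$ does not depend on $s$.
\item The end of $F$ has coordinates $(r,\theta)\in(-\infty,r_1]\times\RR/\pi\ZZ$ in which $\Phi$ is a rotation, $g_s=dr^2+f(r)^2d\theta^2$ and $n_s=c(s)h(r)$. For some $r_0<r_1$, the positive functions $f,h$ are constant on $(-\infty,r_0]$ and satisfy $f'',h''>0$ on $(r_0,r_1]$.
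\item The one-holed torus $F^0=F\setminus\{r<r_0\}$ has negative curvature in its interior. Its boundary length $\ell_0$ is less than the length of every homologically nontrivial closed curve.
\item For all small $\epsilon>0$, the metric
\[
G_\epsilon=g_{\epsilon t}+N^2dt^2,\qquad N=1+\epsilon^2n_{\epsilon t},
\]
has negative sectional curvature on $\operatorname{int}F^0\times\RR$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $O$ be the torus with one cone point of order $2$. The monodromy lifts to a pseudo-Anosov map of a closed surface that is a characteristic cover of $O$. Every pseudo-Anosov class preserves a unique complete Weil--Petersson geodesic \cite{DW}. A power of the lift commutes with the finite deck group, so the deck group fixes this geodesic pointwise.

Take the horizontal lift of the geodesic to the space of hyperbolic metrics; see \cite{Tromba}. We obtain hyperbolic metrics $g_s$ on $O$ with $g_{s+1}=\Phi^*g_s$ and $\dot g=2g(S\,\cdot,\cdot)$. The tensor $S\not\equiv0$ is symmetric, trace-free and divergence-free, so it satisfies the Codazzi equation $d^\nabla S=0$. The first variation of the energy $\iint\tr S^2\,dA\,ds$ shows that $\dot S$ is $L^2$-orthogonal to all trace-free, divergence-free symmetric tensors.

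Write $S^2=\sigma\,\mathrm{Id}$, and let $n$ solve $\Delta n-2n=-2\sigma$. Then $n>0$ by the maximum principle. The variation of the Christoffel symbols is $\nabla_iS^k_j$, so differentiating $\dv S=0$ gives $\dv\dot S=d\sigma$. The trace-free Hessian of $n$ satisfies
\[
\dv\Hess_0n=d(\tfrac12\Delta n-n)=-d\sigma .
\]
Thus $\dot S+\Hess_0n$ is symmetric, trace-free and divergence-free. It is also orthogonal to all such tensors, so it vanishes. Therefore
\[
B:=\dot S+S^2+\Hess n=(\sigma+\tfrac12\Delta n)\,\mathrm{Id}=n\,\mathrm{Id}>0 .
\]

Next we make the data rotationally symmetric near the cone point. A holomorphic quadratic differential on $O$ has at most one simple pole on the underlying torus, so it is a multiple of $dz^2$. In a uniformizing chart $z=w^2$, the tensor $S$ therefore vanishes to second order at $w=0$. In particular, $g_s$ is independent of $s$ at that point. Use normal coordinates for $g_s$ with respect to a fixed frame there. In these coordinates $g_s=dr^2+\sinh^2r\,d\theta^2$, the map $\Phi$ is a rotation, and the horizontal vector field of the bundle is $\partial_s+Y_s$. The field $Y_s$ is odd and divergence-free, and has no linear part. So it is the Hamiltonian field of a function $H_s=O(r^4)$. Since $n$ is even and $\Hess n=n\,\mathrm{Id}$ at the origin, we also have $n=c(s)\cosh r+O(r^4)$.

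Let $\beta=\beta_0(r/r_1)$ be a cutoff that vanishes for $r\le r_1$ and equals $1$ for $r\ge2r_1$. Replace $H_s$ by $\beta H_s$, and $n$ by $c\cosh r+\beta(n-c\cosh r)$. Trivialize the bundle using the new horizontal field. The fibers are still hyperbolic, and the new $S$ is still trace-free. On $\{r\le2r_1\}$ we have $S,\dot S=O(r_1^2)$ and $\nabla S=O(r_1)$, while $\Hess n$ has changed by $O(r_1^2)$. So for small $r_1$,
\begin{equation}\label{eq:B}
B>|d^\nabla S|^2\,\mathrm{Id}\quad\text{everywhere.}
\end{equation}

Now put $r_0=r_1/2$. On $\{r\le r_1\}$, replace $\sinh r$ and $\cosh r$ by functions $f$ and $h$ as in (2) that agree with them near $r_1$. To obtain these, choose $f'\le\cosh r$ and $h'\le\sinh r$ increasing from $0$ at $r_0$. This opens the cone point into a cylinder, and (1) and (2) hold. We have $\ell_0\le\pi\sinh r_1$. A homologically nontrivial curve must leave a fixed disk about the cone point, so its length has a positive lower bound independent of $r_1$ and $s$. This gives (3) for small $r_1$.

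It remains to compute the curvature of $G_\epsilon$. The fibers have shape operator $W=\epsilon S/N$. Let $e_1,e_2$ be an orthonormal frame of a fiber and $e_3$ its unit normal. The sectional curvatures of planes containing $e_3$ are given by the tensor
\[
-N^{-1}\partial_tW-W^2-N^{-1}\Hess N=-\epsilon^2B+O(\epsilon^4).
\]
Outside $\{r<r_1\}$, the Gauss and Codazzi equations then show that the curvature form, evaluated on the bivector $x\,e_1\wedge e_2+\epsilon^{-1}y\wedge e_3$, equals
\[
-x^2\pm2x\,\langle d^\nabla S(e_1,e_2),y\rangle-\langle By,y\rangle+O(\epsilon^2)(x^2+|y|^2).
\]
By \eqref{eq:B} and compactness, this is negative definite for small $\epsilon$. On $\{r\le r_1\}$ the curvature form is diagonal, with entries
\begin{equation}\label{eq:warped}
-\frac{f''}{f},\qquad-\frac{N_{rr}}{N},\qquad-\frac{f'N_r}{fN}.
\end{equation}
These are negative for $r>r_0$.
\end{proof}

The metric $G_\epsilon$ descends to $X$, where $t$ has period $1/\epsilon$. The end $\{r\le r_0\}$ is the product of a flat torus and a ray, and we now bend it slightly. Fix $r_2\in(r_0,r_1)$ and a smooth function $\lambda(r)$ that equals $r$ for $r\le r_2$ and vanishes near $r_1$. Define $G_{\epsilon,\delta}$ by multiplying both $f$ and $N$ by $e^{\delta\lambda(r)}$ on $\{r\le r_1\}$.

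By \eqref{eq:warped}, the curvature of $G_{\epsilon,\delta}$ is negative on $\{r\le r_2\}$ for every $\delta>0$. It is negative everywhere once $\delta$ is small in terms of $\epsilon$. The end $\{r\le r_0\}$ is now a cusp of constant curvature $-\delta^2$. The fibers are minimal, since their area form is independent of $t$.

\begin{lem}\label{lem:cusp}
Fix a small $\epsilon$. If $\delta>0$ is small enough, then no stable surface in $(X,G_{\epsilon,\delta})$ meets $\{r\le r_0\}$.
\end{lem}

\begin{proof}
Suppose there are counterexamples $\Sigma_j$ with $\delta_j\to0$, and let $x_j$ minimize $r$ on $\Sigma_j$. Lift to the universal cover of the end. The planes $\{r=r(x_j)\}$, based at $x_j$, converge to a flat totally geodesic plane. The sheets of $\Sigma_j$ through $x_j$ lie on one side of these planes, so they converge to the same limit by the maximum principle. They are therefore graphs $r=w_j(y)$ over disks whose radii tend to infinity. The function $w_j$ is smallest at the center $y_j$.

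Fix two generators of the deck group $\ZZ^2$, and let $k$ be either one. Its translation length is bounded. The function $w_j(y+k)-w_j(y)$ is nonnegative at $y_j$ and nonpositive at $y_j-k$, so it has a zero. By embeddedness it vanishes identically. Thus $\Sigma_j$ is a torus, which contradicts $\chi(\Sigma_j)<0$.
\end{proof}

For each small $\epsilon$, fix $\delta\in(0,\epsilon)$ so that the curvature is negative and Lemma \ref{lem:cusp} applies. Call the resulting Riemannian manifold $X_\epsilon$.

\section{Minimal surfaces in the product limit}\label{sec:leaves}

Here and in Section \ref{sec:main} we assume that $\epsilon_j\to0$ and that $X_{\epsilon_j}$ contains a stable surface $\Sigma_j$. We will reach a contradiction. Statements about $\Sigma_j$ are meant for large $j$, and constants do not depend on $j$.

Let $\widetilde F$ be the universal cover of $F$, with deck group $\Gamma$, and let $\widetilde F^0$ be the preimage of $F^0$. Take any points $x_j\in\Sigma_j$. Along a subsequence, the pointed universal covers of $X_{\epsilon_j}$ converge to a product $(\widetilde F,g_s)\times\RR$. The pointed universal covers of $\Sigma_j$ converge to a complete, simply connected, immersed minimal surface $L$ of bounded curvature. We call any such limit a \emph{leaf}. By Lemma \ref{lem:cusp}, a leaf lies in $\widetilde F^0\times\RR$. Sheets of $L$ and of its $\Gamma$-translates coincide if they meet.

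On both $\Sigma_j$ and $L$, put $u=\langle\nu,\partial_t\rangle$. Let $K$ be the curvature of $g_s$. On a leaf the height $t$ is harmonic, and
\begin{equation}\label{eq:u}
|\nabla t|^2=1-u^2,\qquad|\nabla u|^2=\tfrac12|A|^2(1-u^2),\qquad Ju=\Delta u+\bigl(|A|^2+K(1-u^2)\bigr)u=0 .
\end{equation}
The height is not constant, because a complete horizontal surface would leave $\widetilde F^0\times\RR$.

We call a zero of $dt$ a \emph{saddle}. On $\Sigma_j$, the saddles are the tangencies with the minimal fibers, so they are isolated and have negative index. The same is true on a leaf. Each saddle of a leaf is therefore a limit of saddles of $\Sigma_j$, whose indices add up to its own. By compactness, the indices are uniformly bounded, and so is the number of saddles in any unit ball. Let $P_j$ be the set of saddles of $\Sigma_j$, and let $m_j=|P_j|$. The Poincar\'e--Hopf theorem gives
\begin{equation}\label{eq:chi}
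0<|\chi(\Sigma_j)|\le Cm_j .
\end{equation}
The injectivity radii of the $\Sigma_j$ are bounded below, so a ball of fixed radius in the universal cover maps to $\Sigma_j$ with bounded multiplicity.

\begin{lem}\label{lem:vertical}
If the distance in $\Sigma_j$ from $x_j$ to $P_j$ tends to infinity, then the leaf is a vertical plane over a geodesic.
\end{lem}

\begin{proof}
The leaves obtained in this way have no saddles. By a diagonal argument, they form a compact family that is closed under change of base point. Choose one whose base point maximizes $|u|$ over the family. Suppose the maximum is positive, say with $0<u<1$. By \eqref{eq:u}, near the base point
\[
\Delta u+\frac{2u|\nabla u|^2}{1-u^2}=-K(1-u^2)u\ge0 .
\]
So $u$ is locally constant, and $K=0$ on an open subset of $\widetilde F^0$. This contradicts Proposition \ref{prop:metric}(3). Hence $u\equiv0$.
\end{proof}

We next describe the leaves with $u>0$, which we call \emph{graphical}. The first part of the proof is a continuation argument of the kind used in \cite{HRS}.

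\begin{lem}\label{lem:graph}
A graphical leaf is the graph of a function $v$ on a convex open set $\Omega\subset\widetilde F^0$. The boundary of $\Omega$ is a locally finite union of disjoint complete geodesics, called \emph{edges}, and the following hold.
\begin{enumerate}
\item On each edge, $v$ tends to $+\infty$ or to $-\infty$. The divergence-free field $Z=\nabla v/\sqrt{1+|\nabla v|^2}$ extends to the edge as the outward or the inward unit normal, respectively.
\item No edge crosses one of its $\Gamma$-translates.
\item If a boundary line of $\widetilde F^0$ is an edge, then its stabilizer in $\Gamma$ preserves $\Omega$ and $v$. We call such an edge \emph{peripheral}. No other edge is asymptotic to a boundary line.
\end{enumerate}
\end{lem}

\begin{proof}
Harnack's inequality gives $|\nabla u|\le Cu$. By \eqref{eq:u}, we then have $|A|\le Cu$ wherever $u\le\frac12$.

Let $x$ be a point where $u$ is very small, and normalize $t(x)=0$. Take Fermi coordinates $(a,b)$ on $\widetilde F$ along the geodesic tangent to the level curve at $x$. Near $x$ the leaf has the form $b=w(a,t)$ with $|a|\le1$, and we may assume $w_t>0$. At $t=0$, both $w$ and $\nabla w$ are $O(u(x))$. As long as they remain small, $w_t$ is comparable to $u$. Hence $w_t(a,t)$ is comparable to $w_t(0,t)$, and $|\nabla w_t|\le Cw_t$. Integrating in $t$ gives
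\[
C^{-1}|w(0,t)|\le|w(a,t)-w(a,0)|\le C|w(0,t)|,\qquad|\nabla w(a,t)-\nabla w(a,0)|\le C|w(0,t)| .
\]
So there is $\kappa>0$, independent of $x$, such that in each direction of $t$ this description persists either until $|w(0,t)|=\kappa$ or forever. In the first case the projection to $\widetilde F$ covers a band of definite width on that side of the level curve. In the second case $w(\cdot,t)$ converges monotonically, while $u$ and $A$ tend to zero, so the limit is a geodesic arc.

Give $L$ the metric pulled back from $\widetilde F$. Where $u$ is not small, $L$ contains a disk of definite radius. Elsewhere, we have shown that it contains such a disk cut off by at most two disjoint geodesic arcs, on which $t\to\pm\infty$. So the completion of $L$ is a surface with geodesic boundary, and any two of its points are joined by a geodesic. Since $\widetilde F$ is simply connected and nonpositively curved, the projection is injective and has convex image. This proves the first assertion and (1). Near an edge, the graph is asymptotic to a vertical half-plane. If an edge crossed a translate, then so would the graph, which proves (2).

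For (3), note that a leaf touching $\{r=r_0\}$ is the vertical plane over a boundary line, by the maximum principle. By compactness there is $r_3>r_0$ with the following property. At any point of $\Sigma_j$ with $r<r_3$, the level curve of $t$ is a regular graph $r=w(\theta)$ for two full turns in each direction. Consider a component of a level set that meets $\{r<r_3\}$, and apply this at a point where $r$ is smallest on the component. As in Lemma \ref{lem:cusp}, the function $w(\theta+\pi)-w(\theta)$ has a zero. So the component closes up after one turn.

Consequently, if $\Omega$ meets the collar $\{r<r_3\}$ of a boundary line, then the generator $p$ of its stabilizer preserves $\Omega$ and $v$. This applies when the line is an edge. It also applies when another edge $e$ is asymptotic to the line. In that case $e$, $pe$ and $p^2e$ would be three edges with a common ideal endpoint. One of them would separate the other two, which is impossible since $\Omega$ is connected.
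\end{proof}

The next statement is where we use stability on all of $\Sigma_j$ at once.

\begin{prop}\label{prop:sign}
For each fixed $\rho$, the number of saddles of $\Sigma_j$ within distance $\rho$ of a zero of $u$ is $o(m_j)$.
\end{prop}

\begin{proof}
Let $U_R$ be the $R$-neighborhood of $P_j$ in $\Sigma_j$. Use polar coordinates about each saddle, following each geodesic for the length $\tau$ over which it minimizes the distance to $P_j$. The Jacobian $y$ satisfies $y''=|K_{\Sigma_j}|\,y$, so $y(d)\le d\,\bigl(1+\int_0^\tau|K_{\Sigma_j}|\,y\bigr)$ for $d\le\tau$. Integrating, and using Gauss--Bonnet and \eqref{eq:chi}, we get
\begin{equation}\label{eq:area}
\Area(U_R)\le\tfrac12R^2\bigl(2\pi m_j+2\pi|\chi(\Sigma_j)|\bigr)\le Cm_jR^2 .
\end{equation}

Since $Ju=0$ on every leaf, $\omega_j=\sup_{\Sigma_j}|Ju|$ tends to zero. Let $\xi$ be the logarithmic cutoff that equals $1$ on $U_R$ and $0$ outside $U_{R^2}$. By \eqref{eq:area},
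\[
I(\xi|u|)=I(\xi u)=\int u^2|\nabla\xi|^2-\int\xi^2u\,Ju\le Cm_j\Bigl(\frac1{\log R}+\omega_jR^4\Bigr).
\]
Let $R=R_j$ tend to infinity so slowly that the right side is $o(m_j)$.

By Kato's inequality, $\mu_j=J|u|-\operatorname{sign}(u)Ju$ is a nonnegative measure. Let $\zeta$ be a $1$-Lipschitz cutoff that equals $1$ on $U_{\rho+1}$ and $0$ outside $U_{\rho+2}$. Then $I(\zeta)\le C_\rho m_j$. Since $I\ge0$, the Cauchy--Schwarz inequality for the associated bilinear form gives
\[
\mu_j(U_{\rho+1})\le-I(\xi|u|,\zeta)+\omega_j\Area(U_{\rho+2})\le I(\xi|u|)^{1/2}I(\zeta)^{1/2}+o(m_j)=o(m_j).
\]

Now suppose that $u$ vanishes within distance $\rho$ of a saddle $x$. We claim that $\mu_j(B_{\rho+1}(x))\ge c_\rho>0$. Otherwise we obtain a leaf on which $J|u|=0$ weakly in the ball of radius $\rho+1$. There $|u|$ equals $1$ at the center and vanishes at an interior point, which contradicts the strong maximum principle. The balls $B_{\rho+1}(x)$, for $x\in P_j$, have bounded overlap, and the proposition follows.
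\end{proof}

Let $\rho_j\to\infty$, and let $P_j'$ be the set of saddles within distance $\rho_j$ of a zero of $u$. If $\rho_j$ grows slowly enough, Proposition \ref{prop:sign} shows that
\begin{equation}\label{eq:bad}
\text{the $2\rho_j$-neighborhood of $P'_j$ has area $o(m_j)$ and contains $o(m_j)$ saddles.}
\end{equation}
Let $\Sigma_j^*$ be the complement of the $\rho_j$-neighborhood of $P_j'$. Consider a leaf based at points of $\Sigma_j^*$. If these points stay at bounded distance from $P_j$, then $u$ is not identically zero and does not change sign on the leaf. So the leaf is graphical for one choice of normal. Otherwise it is vertical, by Lemma \ref{lem:vertical}.

\begin{lem}\label{lem:quasi}
Arcs of regular level sets of $t$ that lie in $\Sigma_j^*$ lift to quasi-geodesics in $\widetilde F^0$, with uniform constants.
\end{lem}

\begin{proof}
We first show that every level arc of length $1$ in $\Sigma_j$ has $\int|\nabla t|\ge c>0$. If not, pass to a leaf. Near a saddle of the leaf, $t$ differs from its critical value by a function with a zero of some finite order $m$. In suitable coordinates its $m$th derivatives in both coordinate directions are nonzero. The same then holds on $\Sigma_j$, so each coordinate line meets each level set at most $m$ times. A level set therefore has length $O(d)$ within distance $d$ of the saddle. Away from the saddles $|\nabla t|$ is bounded below, which is a contradiction.

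On a graphical leaf, $*dt$ is the flux form of $Z$. Since $|Z|<1$ and $\Omega$ is convex, it has a primitive that is $1$-Lipschitz for the distance in $\widetilde F$. The same is true on a vertical leaf. Along a regular level arc we have $\int|\nabla t|=|\int*dt|$. Hence, for any fixed $R$ and all large $j$, a level arc in $\Sigma^*_j$ of length $\ell\le R$ lifts to an arc whose endpoints are at distance at least $c(\ell-1)-1$. The space $\widetilde F^0$ is quasi-isometric to a tree, so the local-to-global principle for quasi-geodesics \cite[Chapter 3]{CDP} finishes the proof.
\end{proof}

\section{Simple curves on a one-holed torus}\label{sec:curves}

Fix two disjoint arcs that cut $F^0$ into a square with its corners removed. The homology cover $E$ of $F^0$ is a plane with a hole at each point of $\ZZ^2$, and the arcs lift to the segments of the grid. A path gives a reduced word in $a^{\pm1},b^{\pm1}$, which records its steps east, west, north and south. For any of the metrics $g_s$, complete geodesics in $F^0$ correspond to bi-infinite reduced words. We call a geodesic \emph{simple} if its lifts to $\widetilde F^0$ do not cross.

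A reduced word is \emph{monotone} if it does not contain both a letter and its inverse. Equivalently, it contains no \emph{reversal}, that is, no subword $xy^kx^{-1}$ with $x,y$ letters and $k\ge1$. A subword $xy$ with $y\ne x^{\pm1}$ is a \emph{corner}. It passes around one of the four corners NE, NW, SW, SE of the square. A \emph{run} is a maximal string of consecutive corners around the same hole. A run is \emph{complete} if the word has a further letter both before it and after it. A \emph{turn} is a finite reduced word containing a reversal whose two corners lie in complete runs.

The lifts of a word are paths in the planar tree dual to the arcs in $\widetilde F^0$. We call the word \emph{simple} if no two lifts share a segment and leave it on opposite sides at its two ends.

\begin{lem}\label{lem:turn}
A given turn occurs at most twice in a simple reduced word.
\end{lem}

\begin{proof}
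We may assume that the word is finite. We claim that its complete runs do not contain all four kinds of corner. Suppose they do. Index the arcs that meet a fixed boundary line of $\widetilde F^0$ by $\ZZ$, and consider all lifts of complete runs that go along this line. Each crosses an interval of arcs, and these intervals cover every step $[i,i+1]$.

Let $[i,i']$ be a longest such interval. Another one, $[k,k']$, covers $[i',i'+1]$, and then $i<k\le i'<k'$. The corresponding lifts of the word share the segment crossing the arcs $k,\dots,i'$. At one end of this segment, only the first lift continues along the boundary line. At the other end, only the second does. This contradicts simplicity and proves the claim.

Shorten the word at both ends to remove the corners of the incomplete runs. In what remains, count the passages through the square. Every letter except the first and the last contributes equally to two opposite sides of the square. Hence
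\[
|n_{NE}+n_{NW}-n_{SE}-n_{SW}|+|n_{NE}+n_{SE}-n_{NW}-n_{SW}|\le2 ,
\]
so the numbers of opposite corners differ by at most one. By the claim, one of the two pairs of opposite corners occurs at most once in total. A reversal uses one corner from each pair, and a corner belongs to at most two reversals. So at most two reversals have both corners in complete runs.
\end{proof}

Call a nonempty proper subset $Q\subset\ZZ^2$ a \emph{cut} if, for each $k\in\ZZ^2$, either $Q+k\subset Q$ or $Q\subset Q+k$. A simple geodesic with monotone word lifts to a line in $E$ that follows a staircase and crosses none of its translates. The holes on one side of this line form a cut, which determines the staircase and hence the line. The next lemma is classical in substance; the length comparison in its proof is that of McShane and Rivin \cite{McR}.

\begin{lem}\label{lem:cut}
Every cut $Q$ is the set of holes on one side of a geodesic line $e_Q\subset E$ with monotone word. This line minimizes length in $E$ between any two of its points, and lies at bounded distance from a Euclidean line.

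If $Q\subsetneq Q'$ are cuts, then $e_Q$ and $e_{Q'}$ are disjoint and at bounded Hausdorff distance. If moreover $Q'\setminus Q$ is finite, then the distance between them tends to zero at both ends.
\end{lem}

\begin{proof}
The semigroup $\{k:Q+k\subset Q\}$ defines a nontrivial invariant total preorder on $\ZZ^2$. So it contains the lattice points with $y>0$, for some nonzero linear function $y$. Thus $\{y>c\}\cap\ZZ^2\subset Q\subset\{y\ge c\}$ for some $c$. The line $\{y=c\}$ contains at most one lattice point, or else a row of them. In the second case $Q$ contains none of the row, all of it, or a half-line. By shifting or tilting the line slightly, we see that $Q$ is a pointwise limit of half-planes of rational slope. So $Q$ is bounded by a staircase, and the corresponding geodesic $e_Q$ is a limit of lifts of nonperipheral simple closed geodesics.

Let $\alpha$ be such a closed geodesic. A shortest multicurve in the homology class $m[\alpha]$ has no crossings, since resolving a crossing would shorten it. Its nonperipheral components are then copies of $\alpha$, so its length is at least $m\,\ell(\alpha)$. A shortcut for a lift of $\alpha$ to $E$ would contradict this for large $m$. So these lifts are minimizing, and so is their limit $e_Q$.

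The staircases of nested cuts are parallel on a large scale and can be pushed off each other. Their geodesics are therefore at bounded distance and do not cross. If $Q'\setminus Q$ is finite, the staircases have the same tails. Geodesics with monotone words stay a definite distance from $\partial F^0$, in a region where the curvature is uniformly negative. So the corresponding rays converge to each other.
\end{proof}

\section{Punctured torus bundles without stable surfaces}\label{sec:main}

We return to the surfaces $\Sigma_j$ of Section \ref{sec:leaves}. Under the assumption that they exist, we prove two statements that contradict each other.

\begin{prop}\label{prop:exists}
There is a graphical leaf all of whose nonperipheral edges have monotone words.
\end{prop}

\begin{proof}
Lift $\Sigma_j$ to the cyclic cover $F\times\RR$, and take the lifts of its saddles with $0\le\epsilon_jt<1$. We work in the three periods $-1\le\epsilon_jt\le2$. There the metrics on the fibers are uniformly equivalent, and we read words using the fixed arcs in $F^0$. Orient the regular level curves by $*dt$.

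A component $\gamma$ of a regular level set in $\Sigma_j^*$ is embedded in the fiber. This holds even when $\Sigma_j$ double covers its image, because a curve in the fiber is two-sided. By Lemma \ref{lem:quasi}, the lifts of $\gamma$ stay uniformly close to their paths in the dual tree. If two such paths cross and continue far enough in all four directions, then the lifts intersect. So the word of $\gamma$ becomes simple after we delete a bounded number of letters at each end. If $\gamma$ is closed, its periodic word is simple, and it contains no turn by Lemma \ref{lem:turn}.

Fix a large constant $C_0$. For a turn $W$ and an integer $R\ge1$, let $Y_j(W,R)$ be the set of initial points of regular level arcs of length $R$ in $\Sigma_j^*$ whose word contains $W$ at least $C_0$ letters from either end. By Lemma \ref{lem:quasi} and the choice of $C_0$, such an occurrence of $W$ is also an occurrence in the shortened word of the whole component $\gamma$. By Lemma \ref{lem:turn}, the set $\gamma\cap Y_j(W,R)$ has length at most $C_R$.

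If this set is nonempty, then $\gamma$ is an arc ending on $\partial\Sigma_j^*$. Its last unit of length lies in the $(\rho_j+1)$-neighborhood of $P_j'$. So, at each regular level, the length of $Y_j(W,R)$ is at most $C_R$ times the length of the level set inside that neighborhood. The coarea formula and \eqref{eq:bad} give
\[
\int_{Y_j(W,R)}|\nabla t|=o(m_j).
\]
Balls of a fixed radius about the saddles have bounded overlap, and there are countably many pairs $(W,R)$. By averaging and a diagonal argument, we can choose saddles $x_j$ outside the $2\rho_j$-neighborhood of $P_j'$ such that
\begin{equation}\label{eq:typical}
\int_{Y_j(W,R)\cap B_{R'}(x_j)}|\nabla t|\longrightarrow0\qquad\text{for all }W,R,R'.
\end{equation}

A leaf based at these points is graphical. Suppose it has a nonperipheral edge whose word is not monotone. By Lemma \ref{lem:graph}(3), this word has no infinite run, so it contains a turn $W$. Level curves of $v$ near the edge follow it for as long as we like. So for some $R$, a fixed open subset of the leaf is approximated by subsets of $Y_j(W,R)$, up to sets of measure zero. This contradicts \eqref{eq:typical}.
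\end{proof}

The next proof combines the flux computations of Jenkins and Serrin \cite{JS} with the ordering of translates familiar from work of Moser \cite{Moser} and Bangert \cite{Bangert}.

\begin{prop}\label{prop:none}
Every graphical leaf has a nonperipheral edge whose word is not monotone.
\end{prop}

\begin{proof}
Suppose that $v\colon\Omega\to\RR$ defines a leaf whose nonperipheral edges all have monotone words. We use only Lemma \ref{lem:graph} and the fact that translates of the graph do not cross, so we are free to replace $v$ by $-v$.

We first show that $v$ descends to a domain in $E$. Let $\Gamma'$ be the subgroup of $[\Gamma,\Gamma]$ that preserves $\Omega$ and $v$, and consider the local isometry $\overline\Omega/\Gamma'\to E$. By Lemma \ref{lem:graph}(3), each peripheral edge gives a circle that maps homeomorphically onto the boundary of a hole. By Lemma \ref{lem:graph}(2), every other edge maps homeomorphically onto a line $e_Q$. Along each such edge, attach the closed half of $E$ that lies on the other side of $e_Q$.

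The resulting surface is complete and covers $E$, with degree one on each boundary circle. After filling in the holes we obtain a connected covering of the plane, so the map is a homeomorphism. Hence $v$ is a function on a domain $D\subset E$, whose complement in the interior of $E$ consists of the attached halves. These halves are disjoint, so there are at most two of them.

Extend $v$ to a continuous function $\bar v\colon E\to[-\infty,\infty]$ that is constant on each attached half. Then $\bar v=\pm\infty$ on the boundary of each hole, and this gives the hole a sign. Let $Q$ be the set of positive holes. For $k\in\ZZ^2$, write $\bar v_k=\bar v(\,\cdot-k)$. We claim that
\begin{equation}\label{eq:order}
\text{if }D\cap(D+k)\ne\emptyset,\text{ then }\bar v\ge\bar v_k\text{ on }E\text{ or }\bar v\le\bar v_k\text{ on }E.
\end{equation}
By Lemma \ref{lem:cut}, a shortest path that starts off a line $e_{Q'}$ meets that line at most once. So $D$ and $D+k$ are convex, and their intersection is connected. Since the graphs do not cross, we may assume that $\bar v\ge\bar v_k$ on the intersection. Follow a shortest path from the intersection to any other interior point of $E$. It leaves the intersection through an edge. By the inequality, this edge can be taken to be a positive edge of $D$ or a negative edge of $D+k$. The path then stays beyond that edge, so $\bar v\ge\bar v_k$ at its endpoint. This proves \eqref{eq:order}.

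The total flux of $Z$ out of a compact region in $\overline D$ is zero. By Lemma \ref{lem:graph}(1), each hole contributes $\pm\ell_0$ according to its sign. Each segment of an edge contributes its length, with the sign of the edge. Any other boundary arc contributes at most its length in absolute value. There are three cases.

\smallskip
\emph{Case 1: $D$ has at most one nonperipheral edge.} Then $D$ contains a half-plane with its holes removed, so it meets all its translates. By \eqref{eq:order}, the set $Q$ is empty, is all of $\ZZ^2$, or is a cut. In each case, for every $m$, the domain $D$ contains an $m\times m$ square whose holes all have the same sign. The flux through this square gives $m^2\ell_0\le Cm$, which fails for large $m$.

\smallskip
\emph{Case 2: $D$ has two nonperipheral edges of the same sign.} We may assume both are positive. The strip $D$ lies at bounded distance from a line $\{y=0\}$, with $y$ linear. Suppose two holes of $D$ differ by a vector $k$ with $y(k)\ne0$. By \eqref{eq:order}, after possibly replacing $k$ by $-k$, we have $\bar v\ge\bar v_k$. Then $\bar v\ge\bar v_{mk}$ for all $m\ge1$. This is impossible, since $\bar v_{mk}=+\infty$ on $D$ for large $m$.

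So $D$ has at most one hole, or its holes lie in a single row $p+\ZZ[\alpha]$, where $\alpha$ is a nonperipheral simple closed geodesic. Take a segment of length $\Lambda$ on one edge, and join its ends to the other edge by shortest paths. These paths have bounded length. Since the edges are minimizing, together they contribute at least $2\Lambda-C$ to the flux out of the enclosed region. In the case of a row, the lifts of $\alpha$ are minimizing, so the region contains at most $\Lambda/\ell(\alpha)+C$ holes. We have $\ell_0<\ell(\alpha)$ by Proposition \ref{prop:metric}(3). In either case the holes contribute at most $\Lambda+C$ in absolute value, which is a contradiction for large $\Lambda$.

\smallskip
\emph{Case 3: $D$ has a positive nonperipheral edge $e_+$ and a negative one $e_-$.} Let $Q_\pm$ be the set of holes on the positive side of $e_\pm$, so that $Q_+\subset Q\subset Q_-$. Since $e_+\ne e_-$, the strip contains a hole. After possibly replacing $v$ by $-v$, we may assume $Q\ne Q_+$.

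The set $Q$ is a cut. Indeed, if $D+k$ meets $D$, we use \eqref{eq:order}. If $D+k$ lies beyond $e_+$, then $Q+k\subset Q_-+k\subset Q_+\subset Q$. If it lies beyond $e_-$, then $Q\subset Q+k$ in the same way.

By Lemma \ref{lem:cut}, the line $e=e_Q$ lies in $\overline D$ and is disjoint from $e_+$. The holes between $e$ and $e_+$ are those of $Q\setminus Q_+$, and they are all positive. Choose one point far out along each end of $e_+$, and join these points to $e$ by shortest paths $\tau_1,\tau_2$. These cut off segments $\sigma_+\subset e_+$ and $\sigma\subset e$, and enclose a region with some number $m$ of holes. Using first the flux and then the fact that $e$ is minimizing, we get
\[
\ell(\sigma_+)+m\ell_0\ \le\ \ell(\sigma)+\ell(\tau_1)+\ell(\tau_2)\ \le\ \ell(\sigma_+)+2\ell(\tau_1)+2\ell(\tau_2).
\]
The lengths $\ell(\tau_i)$ are bounded, so $Q\setminus Q_+$ is finite. By Lemma \ref{lem:cut}, these lengths then tend to zero as the two points go to infinity. So $Q\setminus Q_+$ is empty, contrary to our assumption.
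\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:cusped} and \ref{thm:closed}]
Propositions \ref{prop:exists} and \ref{prop:none} contradict each other, so the sequence $\Sigma_j$ does not exist. Thus $X_\epsilon$ contains no stable surface for all small $\epsilon$. It is complete and negatively curved, and its end is a cusp of constant curvature. This proves Theorem \ref{thm:cusped}. Theorem \ref{thm:closed} now follows from Theorem \ref{thm:filling}.
\end{proof}

\section{Further discussion}\label{sec:further}

Embeddedness is essential in Theorem \ref{thm:closed}. By the surface subgroup theorem of Kahn and Markovi\'c \cite{KM}, every metric on a closed hyperbolic $3$-manifold admits closed two-sided \emph{immersed} stable minimal surfaces; see \cite{Lima}.

Our metrics are far from hyperbolic, since their curvature is about $-1$ on some planes and equals $-\delta^2$ on others. We do not know whether any closed $3$-manifold of constant curvature $-1$ has no stable surface.

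\begin{remark}
The topology of the fiber matters in Sections \ref{sec:curves} and \ref{sec:main}. A bundle with a more complicated fiber can contain a closed essential surface, and then the analogue of Theorem \ref{thm:cusped} fails. We do not know whether every closed, orientable, irreducible, non-Haken $3$-manifold carries some metric with no stable surface. By \cite{Lima}, only hyperbolic manifolds remain to be considered.
\end{remark}

\end{document}
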